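\documentclass[a4paper,12pt]{article}
\usepackage{amssymb,amsmath}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Tr}{{\mathcal T}}
\newcommand{\HH}{{\mathcal H}}
\newcommand{\DD}{{\mathcal D}}
\newcommand{\PP}{{\mathcal P}}
\newcommand{\UU}{{\mathcal U}}
\newcommand{\WW}{{\mathcal W}}
\newcommand{\Ord}{{\mathcal O}}
\newcommand{\e}{\varepsilon}
\newcommand{\p}{\partial}
\newcommand{\one}{{\bf 1}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newenvironment{pf}{\noindent{\sl Proof}: }{\hfill$\Box$\medskip}
\numberwithin{equation}{section}

\title{An Adiabatic Theorem with a Mobility Gap:\\ Landau-Zener Dynamics for Infinitely Many Avoided Crossings}
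\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We consider a slowly driven Anderson model on $\Z^d$ whose Fermi level lies in localized spectrum. There need be no spectral gap, and a deformation of fixed size may take each level through infinitely many avoided crossings. We prove that the adiabatic theorem still holds, in every dimension. The Fermi projection evolves into the instantaneous Fermi projection of the same density, with an error per unit volume that vanishes with the adiabatic parameter $h$. Unless all levels of equal energy move at equal speed, the convergence, averaged over the density, is at best logarithmic. The proof identifies the dynamics on the time scale $|\log h|^{-d}$. The levels become Poisson lines, and a crossing is adiabatic or non-adiabatic according as the two states are closer or farther than $\frac12|\log h|$ in a deterministic tunnelling norm.
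\end{abstract}

\section{Introduction and result}

We consider the Schr\"odinger equation
\begin{equation}\label{eq}
ih\frac{d}{ds}\psi(s)=H(s)\psi(s),\qquad H(s)=A(s)+V,\qquad s\in[0,1],
\end{equation}
on $\ell^2(\Z^d)$, $d\geq1$. Here $h>0$ is the adiabatic parameter, $A(s)$ is a periodic operator and $V$ is a random potential. The propagator is denoted by $U(s,s')$. The equation describes independent electrons in an infinite disordered crystal which is slowly deformed. We ask whether they remain in their ground state as $h\to0$.

For two levels with minimal gap of order $\e$, the answer depends on the Landau-Zener ratio $\e^2/h$ \cite{Ha,Jo}. If the ratio is large, the state follows its eigenvalue. If it is small, the state goes straight through the crossing. Watanabe and Zerzeri \cite{WZ} treated finitely many crossings in each of these two regimes, called adiabatic and non-adiabatic. Higuchi and Watanabe \cite{HW} allowed the regimes to coexist. In a disordered solid the number of crossings is infinite and their gaps accumulate at zero, so both regimes occur for every $h$.

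Kato's theorem \cite{Ka} and its versions for extended systems \cite{ES,BDF} require a spectral gap. The gapless theorems of \cite{AHS,AE} require a regular family of spectral projections. A disordered insulator, such as a quantum Hall sample, has in general only a {\it mobility gap}: the spectrum near the Fermi level is dense, but localized. De Roeck, Elgart and Fraas \cite{DEF} showed in a one-dimensional model that localized eigenvectors hybridize at all scales when $s$ varies, so that there is no spectral flow to follow. They proved a local adiabatic theorem for deformations whose size tends to zero with $h$, and derived Kubo's formula from it. Khemani, Nandkishore and Sondhi \cite{KNS} had predicted that slow driving moves charge over distances of order $|\log h|$. To our knowledge, the adiabatic theorem with a mobility gap has remained open for deformations of fixed size, even for $d=1$. We prove it under the following assumptions.

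\begin{itemize}
\item[(H1)] $A(s)$ is self-adjoint and of class $C^2$ in $s$. It has a fixed finite range and commutes with the translations by $q\Z^d$, for some integer $q\geq1$. Its kernel satisfies $A(s;x,y)\neq0$ whenever $|x-y|=1$.
\item[(H2)] The $V_x$, $x\in\Z^d$, are independent and have a common bounded, compactly supported density $\varrho$.
\end{itemize}

A cube $\Lambda$ whose side is a multiple of $q$ is regarded as a torus. Then $H_\Lambda(s)$ is the operator with periodic boundary conditions, and distances in decay estimates are those of the torus. Put $G_\Lambda(s,z)=(H_\Lambda(s)-z)^{-1}$. The mobility gap is expressed by the usual fractional moment condition on a bounded, relatively open set $\Omega\subset[0,1]\times\R$.

\begin{itemize}
\item[(H3)] There are $\kappa\in(0,1)$ and $C,c>0$ such that, for $\Lambda=\Z^d$ and all large tori,
$$\E\,|G_\Lambda(s,E+i\eta;x,y)|^\kappa\leq Ce^{-c|x-y|},\qquad (s,E)\in\Omega,\quad\eta\neq0 .$$
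\end{itemize}

At strong disorder (H3) holds for every $\Omega$ \cite{AM}. See \cite{AW} for other regimes, such as band edges. For a bounded random operator $B$, covariant under $q\Z^d$, let
$$\Tr(B)=q^{-d}\sum_{x\in[0,q)^d}\E\,B(x,x),\qquad \|B\|_2^2=\Tr(B^*B).$$
Thus $\Tr$ is the trace per unit volume.

\begin{definition}
The integrated density of states is $N(s,E)=\Tr(\one_{(-\infty,E]}(H(s)))$. For $n\in(0,1)$, the Fermi projection of density $n$ is $P_n(s)=\one_{(-\infty,\mu(s)]}(H(s))$, where $N(s,\mu(s))=n$.
\end{definition}

\begin{theorem}[Adiabatic theorem with a mobility gap]\label{main}
Assume {\rm (H1)}, {\rm (H2)} and {\rm (H3)}. Let $n\in(0,1)$ satisfy $\{(s,E)\,;\,N(s,E)=n\}\subset\Omega$. Then
$$\lim_{h\to0}\ \sup_{s\in[0,1]}\big\|U(s,0)P_n(0)U(s,0)^*-P_n(s)\big\|_2=0 .$$
\end{theorem}

\begin{remark}
\begin{description}
\item[]
\item[(A) Reversibility:] Each matrix element of the difference tends to $0$ in mean square. Hence the work done per unit volume converges to the change of the ground state energy. Nothing is assumed about the spectrum away from the Fermi level.
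\item[(B) Tunnelling is the mechanism:] Let $A(s)$ be multiplication by $s(-1)^{x_1}$, let $V_x$ be uniform on $[-2,2]$, and let $n=\frac12$. Then $P_n(0)$ is stationary while $P_n(s)$ moves, so the conclusion fails. It becomes true once an arbitrarily small nearest-neighbour hopping is added.
\item[(C) Scope:] The particles do not interact, and the proof gives no upper bound on the rate of convergence.
\end{description}
\end{remark}

Theorem \ref{main} rests on a description of the individual transitions. Put
$$L=\log(1/h),\qquad \delta=L^{-d},\qquad \Omega_s=\{E\,;\,(s,E)\in\Omega\}.$$
Fix $(s_0,E_0)\in\Omega$. Let $\psi_i$ be the normalized eigenfunctions of $H(s_0)$ with eigenvalues $E_i\in\Omega_{s_0}$. The {\it centre} $x_i$ is the lexicographically first maximum point of $|\psi_i|$. Set
$$e_i=\frac{E_i-E_0}{\delta},\qquad v_i=\langle\psi_i,A'(s_0)\psi_i\rangle,\qquad \Xi_h=\{(x_i/L,e_i,v_i)\}_i .$$
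We view a point $(x,e,v)$ as the {\it line} $t\mapsto e+vt$, located at $x\in\R^d$. Given a norm $\gamma$ on $\R^d$, lines located at $x$ and $x'$ are {\it coupled} if $\gamma(x-x')<\frac12$. A {\it trajectory} follows a line as $t$ increases, and switches to the other line whenever it meets a coupled one.

\begin{theorem}[Landau-Zener dynamics]\label{micro}
Assume {\rm (H1)}, {\rm (H2)} and {\rm (H3)}. For almost every $(s_0,E_0)\in\Omega$ there are a finite, compactly supported measure $\nu=\nu_{s_0,E_0}$ on $\R$ and a norm $\gamma=\gamma_{s_0,E_0}$ on $\R^d$ such that, as $h\to0$:
\begin{enumerate}
\item[{\rm (i)}] $\Xi_h$ converges in law to the Poisson process $\PP$ of intensity $dx\,de\,\nu(dv)$.
\item[{\rm (ii)}] Fix $T,K>0$ and put $U=U(s_0+\delta T,s_0)$. With probability tending to $1$, the trajectory in $\Xi_h$ starting on any line $i$ with $|x_i|\leq KL$, $|e_i|\leq K$ is well defined on $[0,T]$. If $j$ is its line at time $T$, then
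$$|\langle\psi_j,U\psi_i\rangle|\to1,\qquad \delta^{-1}\big\|\big(H(s_0+\delta T)-E_j-\delta Tv_j\big)U\psi_i\big\|\to0$$
in probability, simultaneously for all these $i$.
\end{enumerate}
\end{theorem}

The norm is the exact decay rate of the Green function (Proposition \ref{norm}). So the coupling condition is the condition $\e^2\gg h$. Because non-adiabatic crossings persist, the error $\Ord(h)$ of the gapped theory is lost.

\begin{corollary}\label{slow}
Suppose in addition that the support of $\nu_{s,E}$ contains more than one point for $(s,E)$ in a set of positive measure. Then
$$\liminf_{h\to0}\ |\log h|^d\int_0^1\sup_s\big\|U(s,0)P_n(0)U(s,0)^*-P_n(s)\big\|_2^2\,dn>0 .$$
\end{corollary}

\noindent{\it Outline of the proof.} Theorem \ref{micro} (i) adds velocities to the Poisson statistics of Minami \cite{Mi} and Killip-Nakano \cite{KN}. It is proved by the usual comparison with independent boxes (see also \cite{GK}). For (ii), localization bounds the gaps from above, but we also need matching lower bounds. Averaging over one site shows that $-\log|G(x,y)|$ is almost subadditive, which produces $\gamma$. A crossing occurs at a random time and energy. We transfer the asymptotics of $G$ to that point by using the potential at the two centres as coordinates. Each crossing then falls into one of the two Landau-Zener regimes.

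The limiting trajectories are deterministic given $\PP$, and may revisit lines. We show that they all have the same asymptotic slope, by inserting a line of almost maximal slope which joins the past of one trajectory to the future of another. The occupied states and the density of states therefore obey the same transport equation, and Theorem \ref{main} follows.

Section \ref{pre} contains the time-independent estimates and the proof of Theorem \ref{micro} (i). In Section \ref{pfmain} we deduce Theorem \ref{main} and Corollary \ref{slow} from Theorem \ref{micro}, whose proof is completed in Section \ref{pfmicro}. The limiting trajectories are studied in Appendix \ref{app}.

\section{Preliminaries}\label{pre}

The parameter $s$ is fixed in this section, and constants are uniform in $s$. We write $\Ord(L^{-\infty})$ for a quantity smaller than every negative power of $L$.

\subsection{{\sl Standard estimates}}

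Let $\Lambda$ be $\Z^d$ or a torus. For a finite $S\subset\Lambda$, let $H^S$ be the restriction of $H_\Lambda$ to $\Lambda\setminus S$ and $G^S$ its Green function. The $S\times S$ block of $G=G_\Lambda$ satisfies
\begin{equation}\label{schur}
(G_{SS})^{-1}=V_S-\Sigma_S,\qquad \Sigma_S=z-A_{SS}+A_{SS^c}G^SA_{S^cS},
\end{equation}
and $\Sigma_S$ does not depend on $V_S$. We use the following known facts \cite{AW}.

First, for $H_\Lambda$ and all its restrictions, and for bounded $z$,
\begin{equation}\label{apriori}
\E|G(x,y)|^\kappa\leq C,\qquad\text{and hence}\qquad \E|\Sigma_S(x,y)|^\kappa\leq C .
\end{equation}
At real energies we take boundary values at $E+i0$. They exist almost surely for almost every $E$, and (H3) and \eqref{apriori} extend to them by Fatou's lemma.

Second, spectral averaging gives $\int_\R\one_I(H_\Lambda)(x,x)\,dV_x\leq|I|$ for Borel sets $I$. Hence $N$ is Lipschitz in $E$, and also in $s$ by the min-max principle.

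Third, the number ${\mathcal N}$ of eigenvalues of a torus operator in an interval $I$ obeys Minami's estimate (see \cite{GV} for complex kernels):
\begin{equation}\label{minami}
\E\,{\mathcal N}({\mathcal N}-1)\leq C(|I||\Lambda|)^2 .
\end{equation}

Finally, under (H3) the spectrum of $H(s)$ in $\Omega_s$ is almost surely pure point and simple. In particular the kernel $G(E+i0)$ is Hermitian for almost every $E\in\Omega_s$.

\subsection{{\sl Localized eigenfunctions}}

We need a form of the eigenfunction correlator bound of \cite{AW} which remains effective in very short intervals.

\begin{lemma}\label{loc}
There are $c_0,a_0>0$ such that the eigenfunctions of $H_\Lambda$ with energies in $\Omega_s$ admit constants $B_i\geq1$ with
$$|\psi_i(y)|\leq B_ie^{-c_0|y-x_i|},\qquad|\psi_i(x_i)|\geq B_i^{-1},\qquad \E\sum_{x_i=x,\ E_i\in I}B_i^{a_0}\leq C|I|$$
for all $x\in\Lambda$ and all Borel sets $I\subset\Omega_s$.
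\end{lemma}

\begin{pf}
The ratio $G(y,x)/G(x,x)$ does not depend on $V_x$. It equals $\psi(y)/\psi(x)$ if $\psi$ is an eigenfunction with $\psi(x)\neq0$ whose energy is not one of the countably many eigenvalues of $H^{\{x\}}$. Put $a=\kappa/2$. By (H3), \eqref{schur}, \eqref{apriori} and the Cauchy-Schwarz inequality, the ratio has $a$-th moment at most $Ce^{-c|x-y|/2}$. Spectral averaging in $V_x$ therefore gives
$$\E\sum_{x_i=x,\ E_i\in I}|\psi_i(x)|^2Y_i\leq C|I|,\qquad Y_i:=\sum_y\Big|\frac{\psi_i(y)}{\psi_i(x_i)}\Big|^ae^{c|y-x_i|/4}.$$
The ratios in $Y_i$ have modulus at most $1$, and the sum of their squared moduli is $|\psi_i(x_i)|^{-2}$. Replacing the exponent $2$ by $a$ or $a/2$ shows that $|\psi_i(x_i)|^{-2}\leq\min(Y_i,CY_i^{1/2})$. Take $B_i=Y_i^{1/a}$ and $a_0=a/2$.
\end{pf}

By Bessel's inequality, at most $B^2$ eigenfunctions with $B_i\leq B$ have a given centre. On $\Z^d$, stationarity gives, for covariant $F$ and $I\subset\Omega_s$,
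\begin{equation}\label{trace}
\Tr\big(F\one_I(H)\big)=q^{-d}\,\E\sum_{x_i\in[0,q)^d,\ E_i\in I}\langle\psi_i,F\psi_i\rangle .
\end{equation}
We define $\nu_{s,E}$, for almost every $E\in\Omega_s$, by
$$q^{-d}\,\E\sum_{x_i\in[0,q)^d}f(E_i,v_i)=\int_{\Omega_s}dE\int f(E,v)\,\nu_{s,E}(dv).$$
Its total mass is $\p_EN(s,E)$. Let $\bar v(s,E)$ be its barycentre, with $\bar v=0$ where $\nu_{s,E}=0$ and outside $\Omega$.

\subsection{{\sl Poisson limit of the levels}}

Let $Q$ be a cube with side between $L^{1/2}$ and a constant times $L$. An eigenfunction of $H$ or $H_Q$ is {\it inner} if its centre lies in $Q$ at distance at least $2L^{1/4}$ from $\p Q$.

\begin{lemma}\label{match}
Let $I\subset\Omega_s$ be compact. With probability $1-\Ord(L^{-2d})$, every inner eigenfunction of $H$ or $H_Q$ with energy in $I$ is within $\Ord(L^{-\infty})$ of an eigenfunction of the other operator.
\end{lemma}

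\begin{pf}
By Lemma \ref{loc} and \eqref{minami}, we may assume that $B_i\leq(L+{\rm dist}(x_i,Q))^C$ for both operators, and that the eigenvalues of $H_Q$ are $L^{-5d}$-separated.

An eigenfunction of $H$ centred in $Q$ at distance at least $L^{1/4}$ from $\p Q$ is an $\Ord(L^{-\infty})$ quasimode of $H_Q$. By the separation it is close to one eigenfunction of $H_Q$.

Conversely, an inner eigenfunction $\varphi$ of $H_Q$ is such a quasimode of $H$. Up to $\Ord(L^{-\infty})$ it is thus a combination of eigenfunctions of $H$ with energies in $\Omega_s$. Those centred farther than $L^{1/4}$ from its centre contribute $\Ord(L^{-\infty})$ in total. The others are polynomially many in $L$, and each is close to an eigenfunction of $H_Q$. They cannot all be almost orthogonal to $\varphi$, so one of them is close to $\varphi$.
\end{pf}

The matching is one-to-one by orthogonality. It changes $E_i$ and $v_i$ by $\Ord(L^{-\infty})$ and $x_i$ by $\Ord(\log L)$.

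\medskip\noindent{\sl Proof of Theorem \ref{micro}} (i): Let $E_0$ be a Lebesgue point of $E\mapsto\nu_{s_0,E}$ for the weak topology. Then the mean measure of $\Xi_h$ converges to $dx\,de\,\nu(dv)$. Tile $\Z^d$ by cubes $Q$ of side about $L^{1/2}$, and let $\Xi^Q$ be the configuration built from $H_Q$. The $\Xi^Q$ are independent.

Fix a compact window in the variables $(x,e,v)$. It involves $\Ord(L^{d/2})$ cubes. By Lemma \ref{loc}, the expected number of points of $\Xi_h$ or $\bigcup_Q\Xi^Q$ in the window which are not inner, or have $B_i>\log L$, tends to $0$. The expected number of remaining points in cubes where Lemma \ref{match} fails is $\Ord(L^{-d}\log^2L)$. Hence
$$\E\,\Big|\sum_{p\in\Xi_h}f(p)-\sum_Q\sum_{p\in\Xi^Q}f(p)\Big|\to0$$
for every continuous $f$ with compact support. Each $\Xi^Q$ has mean $\Ord(L^{-d/2})$ in the window. By \eqref{minami}, the second factorial moments add up to $\Ord(L^{-d/2})$. The Laplace functional of $\bigcup_Q\Xi^Q$ therefore converges to that of $\PP$. \hfill$\Box$

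\subsection{{\sl The tunnelling norm}}

Below the spectrum of $-\Delta+V$, the Green function is positive and its decay rate exists by subadditivity \cite{Ze}. Inside the spectrum, we control cancellations by averaging over the potential.

\begin{proposition}\label{norm}
Put $X(x,y)=-\log|G_{\Z^d}(s,E+i0;x,y)|$. For almost every $(s,E)\in\Omega$ there is a norm $\gamma_{s,E}$ such that
$$\E\,|X(x,y)-\gamma_{s,E}(x-y)|=o(|x-y|)\qquad\text{as }|x-y|\to\infty .$$
Moreover $c|x|\leq\gamma_{s,E}(x)\leq C|x|$ and $\E|X(x,y)|\leq C(1+|x-y|)$, uniformly in $(s,E)$.
\end{proposition}

\begin{pf}
{\it Neighbouring sites.} By \eqref{schur} and \eqref{apriori}, $\E|X(x,x)|\leq C$. For $S=\{x,y\}$ we have
\begin{equation}\label{GS}
\Sigma_S(x,y)=G(x,y)\det(V_S-\Sigma_S),\qquad \E\,\big|\log|\det(V_S-\Sigma_S)|\big|\leq C .
\end{equation}
Indeed, \eqref{apriori} bounds both the determinant and its inverse $\det G_{SS}$.

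Let $|x-y|=1$, and let $S'$ be the set of sites outside $S$ within the range of $A$ from $S$. Write $G^S_{S'S'}=(V_{S'}-\Sigma')^{-1}$ as in \eqref{schur}. Then $p=\Sigma_S(x,y)\det(V_{S'}-\Sigma')$ is affine in each $V_u$, $u\in S'$. The coefficient of $\prod_uV_u$ is $-A(x,y)$, which is bounded away from $0$. For each $u$, the probability that $|\alpha V_u+\beta|<\e|\alpha|$ is at most $C\e$. Applying this to one variable after another, we find that $|p|<|A(x,y)|\e^{|S'|}$ has probability at most $C\e$. With \eqref{apriori} and \eqref{GS} this gives $\E|X(x,y)|\leq C$.

{\it Triangle inequality.} Put $u=1/G(y,y)=V_y-\Sigma_{\{y\}}$. For $x,z\neq y$ we have $G(x,z)=G^{\{y\}}(x,z)+uG(x,y)G(y,z)$. Since $uG(x,y)$ and $uG(y,z)$ do not depend on $V_y$,
$$\frac{G(x,z)}{G(x,y)G(y,z)}=u(1+\zeta u),\qquad \zeta\ \text{independent of }V_y .$$
If $y\in\{x,z\}$, the same holds with $\zeta=0$. Let $\e<\frac12$. The event $|u|<\e$ has probability at most $C\e$. If $|\zeta|\geq\e^{1/2}$, the event $|1+\zeta u|<\e$ confines $V_y$ to an interval of length $2\e^{1/2}$. If $|\zeta|<\e^{1/2}$, it forces $|u|\geq\frac12\e^{-1/2}$, which has probability at most $C\e^{\kappa/2}$. Hence
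\begin{equation}\label{tri}
\E\,\big(X(x,z)-X(x,y)-X(y,z)\big)_+\leq C .
\end{equation}
Induction along a path shows that $G(x,y)\neq0$ almost surely and gives the linear bound on $\E|X|$.

{\it The limit.} On $q\Z^d$ the function $\E X(0,x)+C$ is even and subadditive. It is at least $c|x|-C$, by (H3) and Jensen's inequality. So $\gamma(x)=\lim_k k^{-1}\E X(0,kx)$ extends to a norm. Moving $x$ or $y$ to a nearest point of $q\Z^d$ changes $X$ by a bounded amount in $L^1$. Fekete's lemma then yields
\begin{equation}\label{fek}
\E X(x,y)\geq\gamma(x-y)-C .
\end{equation}

Given $\e>0$, choose finitely many vectors $\xi\in q\Z^d$ with $\e$-dense directions, $|\xi|\geq1/\e$ and $\E X(0,\xi)\leq\gamma(\xi)+\e|\xi|$. Every large $x$ lies within $C\e|x|$ of some $k\xi$. By \eqref{tri},
$$\E\Big(X(0,x)-\sum_{l<k}X(l\xi,(l+1)\xi)\Big)_+\leq C\e|x| .$$
The mean ergodic theorem for the shift by $\xi$ gives $\E(X(0,x)-\gamma(x))_+\leq C\e|x|$ for large $x$. By \eqref{fek}, the negative part satisfies a bound of the same form.
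\end{pf}

\section{Proof of Theorem \ref{main}}\label{pfmain}

In this section we use Theorem \ref{micro} and Proposition \ref{lln}.

\subsection{{\sl The mean velocity}}

Let $\chi$ be smooth with compact support in $\Omega\cap\{0<s<1\}$, and put $\chi_s=\chi(s,H(s))$. With $U=U(s+\delta T,s)$, define
\begin{equation}\label{Z}
Z(s)=\frac{U^*H(s+\delta T)U-H(s)}{\delta T}=\frac1{\delta T}\int_s^{s+\delta T}U(s',s)^*A'(s')U(s',s)\,ds' .
\end{equation}
This operator is uniformly bounded.

\begin{lemma}\label{velocity}
$\displaystyle\lim_{T\to\infty}\limsup_{h\to0}\int\big\|\big(Z(s)-\bar v(s,H(s))\big)\chi_s\big\|_2^2\,ds=0$.
\end{lemma}

\begin{pf}
Since $L^d\delta=1$, formula \eqref{trace} and stationarity bound the integrand by
$$C\int dE_0\ \E\sum_{(x_i/L,\,e_i)\in[0,1]^{d+1}}\big\|\big(Z(s)-\bar v(s,E_i)\big)\psi_i\big\|^2 ,$$
where $E_0$ runs over a compact subset of $\Omega_s$. By Lemma \ref{loc}, the expectation is uniformly bounded, and at Lebesgue points we may replace $\bar v(s,E_i)$ by $\bar v(s,E_0)$. Theorem \ref{micro} (ii) gives
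$$Z(s)\psi_i=T^{-1}(e_j+Tv_j-e_i)\psi_i+o(1).$$
The number of terms converges in law and in expectation, so it is uniformly integrable. Thus, for almost every $(s,E_0)$, the expectation tends to
$$\E\sum_{p\in\PP\cap([0,1]^{d+1}\times\R)}\Big|\frac{e_p(T)-e_p(0)}{T}-\bar v(s,E_0)\Big|^2 ,$$
where $e_p(t)$ is the height of the trajectory starting on $p$. This tends to $0$ as $T\to\infty$ by Proposition \ref{lln}. We conclude by dominated convergence.
\end{pf}

\subsection{{\sl The transport equation}}

Let $\rho$ be covariant with $0\leq\rho\leq1$, and put $\rho_h(s)=U(s,0)\rho\,U(s,0)^*$. Define
$$M_h(s,E)=\Tr\big(\rho_h\one_{(-\infty,E]}(H)\big),\qquad J_h(s,E)\,dE=\Tr\big(\rho_hA'\one_{dE}(H)\big).$$
Then $0\leq\p_EM_h\leq\p_EN\leq C$ and $|J_h|\leq C$.

For a polynomial $f$ we have $\p_sf(H)=A'f'(H)+[H,Y]$, where $Y$ is a polynomial in $H$ and $A'$. Also
$$\frac d{ds}\Tr(\rho_hY)=\Tr(\rho_hY')+\frac ih\Tr(\rho_h[H,Y]).$$
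The commutator therefore contributes $\Ord(h)$ after integration in $s$, and
$$\Big[\int f(E)\,\p_EM_h(s,E)\,dE\Big]_{s_1}^{s_2}=\int_{s_1}^{s_2}\!\!\int f'(E)J_h\,dE\,ds+\Ord(h).$$
The densities $\p_EM_h$ are bounded and supported in a fixed interval, and each of their moments is Lipschitz in $s$, uniformly in $h$. So any sequence $h\to0$ has a subsequence along which $M_h\to M$ uniformly and $J_h\to J$ weakly-$*$. The limit $M$ is Lipschitz, and $\p_sM=-J$.

For $0\leq s'-s\leq\delta T$ we have $U(s',s)\chi_sU(s',s)^*=\chi_{s'}+\Ord(\delta T)$, because $\chi_s$ is $C^1$ in $s$ and commutes with $H(s)$. By \eqref{Z} and the cyclicity of $\Tr$,
$$\iint\chi J_h\,dE\,ds=\int\Tr\big(\rho_h(s)Z(s)\chi_s\big)\,ds+\Ord(\delta T).$$
Lemma \ref{velocity} now gives $J=\bar v\,\p_EM$ in $\Omega$. The choice $\rho=1$ has $M=N$. Hence
\begin{equation}\label{transport}
\p_sM+\bar v\,\p_EM=0,\qquad \p_sN+\bar v\,\p_EN=0\qquad\text{a.e. in }\Omega .
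\end{equation}

\subsection{{\sl Conservation of the Fermi sea}}

By compactness, $\{|N-n|\leq\e\}\subset\Omega$ for small $\e$. Let $\phi\geq0$ be smooth, of integral $1$, and supported in $[n-\e,n+\e]$. In the sense of distributions,
$$\frac d{ds}\int M\phi(N)\,\p_EN\,dE=\int\phi(N)\big(\p_sM\,\p_EN-\p_EM\,\p_sN\big)\,dE=0 .$$
The first equality holds for Lipschitz $M,N$ by mollification, and the second is \eqref{transport}. The integral on the left is continuous in $s$, hence constant. It is within $\e$ of $M(s,\mu(s))$, since $0\leq\p_EM\leq\p_EN$. Therefore $M(s,\mu(s))$ is constant.

For $\rho=P_n(0)$ the constant is $n$. Since
$$\|\rho_h(s)-P_n(s)\|_2^2=2n-2M_h(s,\mu(s)),$$
Theorem \ref{main} follows. \hfill$\Box$

\medskip\noindent{\sl Proof of Corollary \ref{slow}}: Put $s'=s+\delta$ and $U=U(s',s)$. Let $\pi$ be the probability measure $\Tr(\one_{dE}(H(s))U^*\one_{dE'}(H(s'))U)$. By the triangle inequality, four times the integral in the corollary is at least
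$$\int_0^1\|UP_n(s)U^*-P_n(s')\|_2^2\,dn=\iint|N(s,E)-N(s',E')|\,\pi(dE,dE').$$
Expand this as in Lemma \ref{velocity}, with $T=1$, and linearize $N$ at $(s,E_0)$ using \eqref{transport}. By Fatou's lemma, for almost every $s$ the lower limit after division by $\delta$ is at least
$$\int_{\Omega_s}\p_EN(s,E_0)\ \E\sum_{p\in\PP\cap([0,1]^{d+1}\times\R)}|e_p(1)-e_p(0)-\bar v(s,E_0)|\ dE_0 .$$
If the support of $\nu$ has more than one point, then with positive probability one of these lines has slope different from $\bar v$ and meets no coupled line during $[0,1]$. So the last integral is positive for some admissible $s$. \hfill$\Box$

\section{Proof of Theorem \ref{micro}}\label{pfmicro}

It remains to prove (ii). Let $\WW$ be the square $|s-s_0|,|E-E_0|\leq K'\delta$, where $K'$ is large in terms of $K$ and $T$. We take $(s_0,E_0)$, with $0<s_0<1$, so that (i) holds. We also require it to be a Lebesgue point of $\gamma_{s,E}$ and of each of the functions
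$$(s,E)\mapsto\sup_{|x-y|\geq k}\frac{\E|X(x,y)-\gamma_{s,E}(x-y)|}{|x-y|},\qquad k=1,2,\dots,$$
and a point where these functions tend to $0$ as $k\to\infty$. Almost every point of $\Omega$ qualifies. With $\gamma=\gamma_{s_0,E_0}$, Proposition \ref{norm} then gives, for every $C$,
\begin{equation}\label{leb}
\frac1{|\WW|}\iint_\WW\ \sup_{|x-y|\leq CL}\frac{\E|X(x,y)-\gamma(x-y)|}{L}\,ds\,dE\to0 .
\end{equation}

\subsection{{\sl Reduction to a torus}}

Let $\Lambda$ be a cube of side $RL+\Ord(1)$ centred at $0$, where $R$ is a large constant.

\begin{lemma}\label{events}
There is $C_1$, independent of $R$, such that for any $\eta\in(0,\frac1{10})$ and $D>0$ the following hold with probability tending to $1$.
\begin{enumerate}
\item[{\rm (a)}] If $(s,{\rm Re}\,z)\in\WW$, $|{\rm Im}\,z|\leq1$ and ${\rm dist}(z,\sigma(H_\Lambda(s)))\geq h$, then $|G_\Lambda(s,z;x,y)|\leq h^6$ for all $x,y$ at torus distance at least $C_1L$.
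\item[{\rm (b)}] Let $S=\{x,y\}\subset\Lambda$ with $|x|_\infty\leq RL/4$. Let $(s,E)\in\WW$, $E\notin\sigma(H^S_\Lambda(s))$, be a zero of the map
$$(s,E)\mapsto\big(V_x-\Sigma_S(x,x),\ V_y-\Sigma_S(y,y)\big)$$
at which the Jacobian has modulus at most $D$. Then, at this point,
\begin{equation}\label{typical}
\begin{aligned}
\gamma(x-y)\leq(\tfrac12-2\eta)L\ &\Longrightarrow\ |\Sigma_S(x,y)|\geq h^{\frac12-\eta},\\
\gamma(x-y)\geq(\tfrac12+2\eta)L\ &\Longrightarrow\ |\Sigma_S(x,y)|\leq h^{\frac12+\eta}.
\end{aligned}
\end{equation}
\end{enumerate}
\end{lemma}

\begin{pf}
(a) For large $C_1$, (H3) and a union bound give $|G_\Lambda(x,y)|\leq h^7$ on a grid of mesh $h^9$ in $(s,z)$. The resolvent identity extends the bound to the stated points, with error $\Ord(h^7)$.

(b) The operators $H$ and $H_\Lambda$ differ only near $\p\Lambda$. By the resolvent identity, (H3) and the Cauchy-Schwarz inequality,
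$$\E|G_\Lambda(x,y)-G_{\Z^d}(x,y)|^{\kappa/2}\leq C(RL)^de^{-cRL/10}.$$
For large $R$ the difference is thus at most $h$, with probability tending to $1$. Let ${\mathcal B}_{xy}\subset\WW$ be the set where \eqref{typical} fails. By \eqref{GS}, which also holds on $\Lambda$, and \eqref{leb}, we have $\E|{\mathcal B}_{xy}|=o(\delta^2)$ uniformly in $x,y$.

Now fix the potential outside $S$. This determines ${\mathcal B}_{xy}$ and the map $\Phi=(\Sigma_S(x,x),\Sigma_S(y,y))$. If (b) fails for this pair, then $(V_x,V_y)$ lies in the image under $\Phi$ of ${\mathcal B}_{xy}\cap\{|\det\Phi'|\leq D\}$. By the area formula, this has probability at most $\|\varrho\|_\infty^2D|{\mathcal B}_{xy}|$. There are $\Ord(\delta^{-2})$ pairs, so the total probability tends to $0$.
\end{pf}

By Lemmas \ref{loc} and \ref{match}, the configuration of $H_\Lambda(s_0)$ converges to $\PP$ restricted to $|x|_\infty<R/2$, and we may replace the eigenfunctions of $H(s_0)$ by those of $H_\Lambda(s_0)$ at the cost $\Ord(L^{-\infty})$. From now on $\psi_i$ denotes the latter.

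It suffices to prove (ii) along a subsequence of any given sequence $h\to0$. The constants $B_i$ in bounded windows are tight, by Lemma \ref{loc}. Passing to a subsequence and using Skorokhod's representation, we may therefore assume that almost surely:
\begin{itemize}
\item the points $(x_i/L,e_i,v_i)$ converge locally to those of $\PP$, each with bounded $B_i$;
\item for all rational $\eta$ and $D$, (a) and (b) hold when $h$ is small.
\end{itemize}
The limiting lines have distinct locations, no three are concurrent, none meet at time $0$ or $T$, and $\gamma(x-x')\neq\frac12$ for every pair.

We also assume that the trajectories in (ii) stay in $|x|_\infty\leq R/8$ during $[0,T]$. By Proposition \ref{lln}, the probability of this tends to $1$ as $R\to\infty$. For large $R$, the lines coupled to them lie in $|x|_\infty<R/4$. Each trajectory meets finitely many lines located in the cube, and has the same sequence of meetings in $\Xi_h$ for small $h$. The rest of the proof is deterministic, and its constants may depend on the realization.

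After removing a scalar phase, \eqref{eq} on $\Lambda$ becomes $i\tilde h\,\p_t\psi=\HH(t)\psi$, where
$$\tilde h=h/\delta^2,\qquad \HH(t)=\delta^{-1}\big(H_\Lambda(s_0+\delta t)-E_0\big),\qquad\HH'=A'(s_0)+\Ord(\delta),\qquad\HH''=\Ord(\delta).$$
Let $\DD(t)$ be the operator with eigenvalues $e_i+tv_i$ in the full eigenbasis $(\psi_i)$ of $\HH(0)$.

\begin{lemma}\label{res}
The difference $(\HH(t)-z)^{-1}-(\DD(t)-z)^{-1}$ and its $t$-derivative tend to $0$ in norm. The convergence is uniform for $t\in[0,T]$ and bounded $z$ at a fixed positive distance from $\sigma(\DD(t))$.
\end{lemma}

\begin{pf}
The operator $F=A'(s_0)-\DD'$ is bounded and has zero diagonal in the basis $(\psi_i)$. For fixed $k$, its block on the indices with $|e_i|\leq k$ tends to $0$, because these finitely many eigenfunctions move apart. Letting $k\to\infty$, we get
$$(\HH(0)-i)^{-1}F(\HH(0)-i)^{-1}\to0 .$$
Both $\HH(t)$ and $\DD(t)$ are bounded perturbations of $\HH(0)$, with $\HH-\DD=tF+\Ord(\delta)$ and $\HH'-\DD'=F+\Ord(\delta)$. The resolvent identities give the claim, first for $z=i$ and then for the other $z$.
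\end{pf}

Thus, away from meetings, line $i$ corresponds to a uniformly isolated simple eigenvalue $e_i+tv_i+o(1)$ of $\HH(t)$, with eigenvector $\psi_i+o(1)$.

\subsection{{\sl The gap at a crossing}}

Suppose that a trajectory arrives on line $i$ at a meeting with line $j$. The limits of $v_i$ and $v_j$ are different. Fix a small rectangle $\UU$ around the meeting point in the $(t,e)$-plane. We choose it so that both lines leave through its vertical sides and all other lines stay away.

Let $\Pi(t)$ be the spectral projection of $\HH(t)$ for the two eigenvalues in $\UU$. Lemma \ref{res} gives $\Pi'=o(1)$. Parallel transport yields an orthonormal basis $u_1=\psi_i+o(1)$, $u_2=\psi_j+o(1)$ of its range, with $u_a'=\Pi'u_a=o(1)$. The matrix $k(t)$ of $\HH(t)$ in this basis has $k_{ab}'=\langle u_a,\HH'u_b\rangle$. Hence
\begin{equation}\label{k}
k(t)={\rm diag}(e_i+tv_i,\ e_j+tv_j)+o(1)\quad\text{in }C^1,\qquad k''=\Ord(1).
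\end{equation}

\begin{proposition}\label{gap}
There are $\eta\in(0,\frac1{10})$, a point $(t_*,e_*)$ tending to the meeting point, and $\e_*\geq0$ such that
\begin{equation}\label{cone}
\|k(t)-e\|\asymp\e_*+|t-t_*|+|e-e_*|\qquad\text{in }\UU .
\end{equation}
If the lines are coupled, then $\e_*\geq h^{-\eta}\tilde h^{1/2}$. Otherwise $\e_*\leq h^{\eta}\tilde h^{1/2}$.
\end{proposition}

\begin{pf}
Let $S=\{x_i,x_j\}$, and let $W(t)$ be the $2\times2$ matrix of the values of $u_1,u_2$ on $S$. Then $W={\rm diag}(\psi_i(x_i),\psi_j(x_j))+o(1)$ in $C^1$, and $W^{-1}$ is bounded by Lemma \ref{loc}. With $s=s_0+\delta t$ and $E=E_0+\delta e$,
$$\delta\,G_\Lambda(s,E)_{SS}=W\big((k-e)^{-1}+r\big)W^*,$$
where $WrW^*$ is the $S\times S$ block of $(1-\Pi)(\HH-e)^{-1}$. By Cauchy's formula and Lemma \ref{res}, this block differs by $o(1)$ in $C^1(\UU)$ from
$$\sum_{l\neq i,j}\frac{\psi_l|_S\,(\psi_l|_S)^*}{e_l+tv_l-e}.$$
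The terms with $|e_l|\leq k_0$ tend to $0$ by localization, and the others add up to $\Ord(1/k_0)$. The same is true of their derivatives. So $r=o(1)$ in $C^1(\UU)$. By \eqref{schur},
$$m:=\delta^{-1}(V_S-\Sigma_S)=(W^*)^{-1}(k-e)\big(1+r(k-e)\big)^{-1}W^{-1}.$$
Therefore $\|m\|\asymp\|k-e\|$, and
$$m={\rm diag}\Big(\frac{e_i+tv_i-e}{|\psi_i(x_i)|^2},\ \frac{e_j+tv_j-e}{|\psi_j(x_j)|^2}\Big)+o(1)\qquad\text{in }C^1(\UU).$$
The map $(t,e)\mapsto(m_{11},m_{22})$ is thus uniformly bi-Lipschitz, and has a zero $(t_*,e_*)$ tending to the meeting point. Since $\nabla m_{12}=o(1)$, we obtain \eqref{cone} with $\e_*=|m_{12}(t_*,e_*)|$.

The corresponding energy is not an eigenvalue of $H_\Lambda^S$. Indeed, an eigenvector would either create a pole of $\Sigma_S$, or be an element of ${\rm Ran}\,\Pi$ vanishing on $S$. Both are impossible. The Jacobian in Lemma \ref{events} (b) equals that of $(m_{11},m_{22})$ and is bounded. So \eqref{typical} applies to $|\Sigma_S(x_i,x_j)|=\delta\e_*$. It remains to choose $\eta$ small, using $\lim\gamma(x_i-x_j)/L\neq\frac12$.
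\end{pf}

\subsection{{\sl Passage through the crossings}}

Let $e(t)$ be a simple eigenvalue of $\HH(t)$ on $[t_1,t_2]$, at distance at least $g(t)\in(0,1]$ from the others. Let $\varphi$ be a normalized eigenvector with $\langle\varphi,\varphi'\rangle=0$, and let $R_\perp$ be the reduced resolvent. The usual first corrector $\varphi_1=-iR_\perp^2\HH'\varphi$ satisfies
$$\big(i\tilde h\,\p_t-\HH+e\big)(\varphi+\tilde h\varphi_1)=i\tilde h^2\varphi_1',\qquad\varphi_1=\Ord(g^{-2}),\qquad\varphi_1'=\Ord(g^{-3}).$$
By Duhamel's formula, $\varphi(t_1)$ evolves into $\varphi(t_2)$, up to a phase and an error
\begin{equation}\label{adi}
C\tilde h\Big(g(t_1)^{-2}+g(t_2)^{-2}+\int_{t_1}^{t_2}g^{-3}\,dt\Big).
\end{equation}
Between the rectangles $\UU$ this is $\Ord(\tilde h)$. Inside one of them, \eqref{cone} allows us to take $g(t)=c(\e_*+|t-t_*|)$.

\medskip\noindent{\it Adiabatic regime.} If the lines are coupled, \eqref{adi} is $\Ord(\tilde h/\e_*^2)=\Ord(h^{2\eta})$ across $\UU$. The state follows the continuous eigenvalue, which enters along line $i$ and leaves along line $j$.

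\medskip\noindent{\it Non-adiabatic regime.} If they are not coupled, put $\theta=h^{-\eta/2}\tilde h^{1/2}$. For $|t-t_*|\geq\theta$, \eqref{k} and \eqref{cone} give
$$k(t)-e_*=(t-t_*)\big({\rm diag}(v_i,v_j)+o(1)\big).$$
On each side there is thus an eigenvector $\varphi(t)=\psi_i+o(1)$. By \eqref{adi}, it is followed with error $\Ord(\tilde h/\theta^2)=\Ord(h^\eta)$. Moreover
$$k(t_*\pm\theta)-e_*=\pm\theta k'(t_*)+\Ord(\e_*+\theta^2).$$
With suitable phases, $\varphi(t_*+\theta)-\varphi(t_*-\theta)$ is therefore $\Ord(\e_*/\theta+\theta)$.

For $|t-t_*|\leq\theta$, define $\varphi(t)$ and $e(t)$ by affine interpolation. Then $(\HH-e)\varphi$ vanishes at both ends and has second derivative $\Ord(1+\e_*/\theta^2)$. So it is $\Ord(\e_*+\theta^2)$. Duhamel's formula bounds the error on this interval by
$$C\Big(\frac{\e_*}\theta+\theta+\frac{\theta(\e_*+\theta^2)}{\tilde h}\Big)=\Ord(h^{\eta/2}).$$
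The state stays on line $i$.

\medskip\noindent{\it Return to $\Z^d$.} Every eigenvector $\varphi(t)$ used above has modulus at least $c$ at some centre $x$ with $|x|_\infty\leq RL/4$. In the original units, its eigenvalue is isolated by at least $ch^{1/2}$. Write its spectral projection and $R_\perp^2$ as integrals of the resolvent over a circle whose radius is half of this bound. Lemma \ref{events} (a) shows first that $\varphi=\Ord(h^6)$ beyond distance $C_1L$ from $x$, and then that $\varphi_1=\Ord(h^4)$ beyond distance $3C_1L$.

For large $R$, all our approximate solutions, including the interpolated ones, are thus $\Ord(h^4)$ near $\p\Lambda$. Extended by zero, they are approximate solutions on $\Z^d$, with an additional Duhamel error $\Ord(h^2)$.

We now add the errors over the finitely many meetings and take the smallest $\eta$. If the trajectory ends on line $j$, then up to a phase
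$$U\psi_i=\varphi(T)+\Ord(h^{\eta/2}),\qquad\varphi(T)=\psi_j+o(1).$$
The vector $\varphi(T)$ is an $\Ord(h^3)$ quasimode of $H(s_0+\delta T)$ with energy $E_j+\delta Tv_j+o(\delta)$. Since $h^{\eta/2}$ and $L^{-\infty}$ are $o(\delta)$, letting $R\to\infty$ proves (ii). \hfill$\Box$

\appendix
\section{{\sl Trajectories among Poisson lines}}\label{app}

Let $\gamma$ be a norm and $\nu\neq0$ a finite, compactly supported measure with barycentre $\bar v$. Let $\PP$ be Poisson with intensity $dx\,de\,\nu(dv)$. Without the variable $x$, and with all lines coupled, the trajectories are the colliding particles of Harris \cite{Har} and keep their order. Here they can overtake one another. We use instead Hopf's idea of comparing forward and backward time averages. For the Mecke formula and Palm measures, see \cite{LP}.

\begin{proposition}\label{lln}
Almost surely, every trajectory is defined for all $t\in\R$, switches finitely often in bounded intervals, and satisfies $e(t)/t\to\bar v$ as $t\to\pm\infty$.
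\end{proposition}

\begin{pf}
If $\nu$ is concentrated at one point there are no meetings. We exclude this case.

{\it Step 1: existence.} Starting from a given line, consider chains of $k$ further distinct lines, each coupled to the previous one, with increasing meeting times in $[0,T]$. By the Mecke formula their expected number is at most $(CT)^k/k!$. After erasing loops, every new line visited by the trajectory is the end of such a chain. So only finitely many lines are visited. Two lines meet at most once and no three are concurrent, so there are finitely many switches. The same holds backward in time.

{\it Step 2: asymptotic slopes.} For each $t$, following the trajectories from time $0$ to time $t$ is a bijection of $\PP$ which commutes with translations in $(x,e)$. The shear $(x,e,v)\mapsto(x,e+tv,v)$ preserves the law of $\PP$. By the mass transport principle, the configuration seen from a trajectory is therefore stationary in $t$ under the Palm measure. Birkhoff's theorem gives, almost surely,
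\begin{equation}\label{star}
\lim_{t\to+\infty}\frac{e(t)}t=\lim_{t\to-\infty}\frac{e(t)}t=:w\qquad\text{for every trajectory}.
\end{equation}
The Palm mean of $w$ is $\bar v$.

Let $b=\max{\rm supp}\,\nu$. On the invariant event $\{w=b\}$ the instantaneous slope has mean $b$. So it equals $b$ at almost all times, and the trajectory never switches. But every line almost surely meets a coupled line. Hence $w<b$ for every trajectory.

{\it Step 3: insertion of a line.} Fix $(x,e)$ and consider the {\it probe} $\ell=(x,e,b)$, which is not added to $\PP$. It meets coupled lines at the times of a Poisson process of finite positive rate. Fix a rational $t_0$. Let $\Gamma$ and $\Gamma'$ be the trajectories through the last such meeting before $t_0$ and the first one after $t_0$. We claim that $w(\Gamma)=w(\Gamma')$.

The height of $\Gamma$ relative to $\ell$ is non-increasing. It has negative slope at the meeting time $t_\Gamma$, and asymptotic slope $w(\Gamma)-b<0$ at both ends. Its modulus is therefore at least $c|t-t_\Gamma|$ for some $c>0$. The same is true for $\Gamma'$.

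Let $\ell_u$ be the line of slope $u$, located at $x$, which agrees with $\ell$ at time $t_0$. If $u$ is close enough to $b$, each of $\Gamma$ and $\Gamma'$ meets $\ell_u$ exactly once. These two points are still consecutive meetings of $\ell_u$ with coupled lines. So $\PP\cup\{\ell_u\}$ has a trajectory made of the past of $\Gamma$, a segment of $\ell_u$, and the future of $\Gamma'$.

By the Mecke formula and translation invariance, for $\nu$-almost every $u$ the configuration $\PP\cup\{\ell_u\}$ satisfies \eqref{star} almost surely. Take a deterministic sequence of such $u$ tending to $b$, possibly a constant sequence. This proves the claim. As $t_0$ is arbitrary, all trajectories which meet $\ell$ on a coupled line have the same asymptotic slope $W(x,e)$.

{\it Step 4: the slope is deterministic.} Split $\PP$ into three independent parts. Let $\PP_0$ consist of the lines of slope less than $b$, and $\PP_+$, $\PP_-$ of the lines of slope $b$ above and below $\ell$.

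The maps $(x',e',v)\mapsto(x',e'+t(v-b),v)$ preserve $W(x,e)$, fix $\PP_\pm$, and are mixing on $\PP_0$. Hence $W(x,e)$ is almost surely a function of $(\PP_+,\PP_-)$. Before meeting $\ell$, a trajectory lies above $\ell$. Its backward slope, which is $W(x,e)$, is thus a function of $(\PP_0,\PP_+)$. In the same way, the forward slope shows that $W(x,e)$ is a function of $(\PP_0,\PP_-)$. By independence, $W(x,e)$ is almost surely constant. By stationarity, the constant does not depend on $(x,e)$.

Every trajectory has a segment of slope less than $b$, and this segment meets a coupled probe with rational $(x,e)$. So all trajectories have the same deterministic slope. By Step 2 it equals $\bar v$.
\end{pf}

\end{document}
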